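\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Mean-field limit for short-range spin glass dynamics]
{The mean-field limit for Glauber dynamics of short-range spin glasses in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Glauber dynamics of the Edwards--Anderson spin glass on $\Z^d$
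converges, as $d\to\infty$, to the process predicted by dynamical mean-field
theory, at every positive temperature and on every bounded time interval. For
Gaussian or $\pm1$ couplings the relative entropy per site is of exact order
$1/d$. The convergence extends, uniformly in the volume, to independent couplings
with any variance profile under a Lindeberg condition.
\end{abstract}

\maketitle

\section{Introduction and results}

Attach an Ising spin $\sigma_i$ and an independent Poisson clock of rate one to
each site $i$ of a set $V$. When the clock of $i$ rings at time $t$, the spin
receives the value $\eta=\pm1$ with probability $p(\eta,h_i(t))$, where
\begin{equation}\label{eq:model}
p(\eta,h)=\frac{1+\eta\tanh(\beta h+b)}2,\qquad
h_i(t)=\sum_{j\in V}J_{ij}\sigma_j(t).
\end{equation}
The inverse temperature $\beta\in(0,\infty)$ and the external field $b\in\R$ are
arbitrary. The couplings $J_{ij}=J_{ji}$ are independent centred random variables,
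with $J_{ii}=0$, whose variances $v_{ij}$ satisfy $\sum_jv_{ij}\le1$. The initial
spins are independent of each other, of the clocks and of $J$. The main example is
the \emph{Edwards--Anderson model} \cite{EA}, in which
\begin{equation}\label{eq:EA}
V=\Z^d,\qquad J_{ij}=(2d)^{-1/2}g_{ij}\one_{\{|i-j|=1\}},
\end{equation}
and the $g_{ij}$ are copies of a variable $g$ with mean zero and variance one.

When each spin has many weak couplings, one expects $h_i$ to split into two parts.
The field that would be present without the spin $i$ should be Gaussian. The rest
is the reaction of the neighbours to the past of $\sigma_i$, and it should be
linear. For \eqref{eq:EA} this suggests that each spin evolves on its own, in a field
\begin{equation}\label{eq:dmft}
h(t)=\xi(t)+\int_0^tr(t,s)\sigma(s)\dd s,\qquad
\E\,\xi(t)\xi(s)=\E\,\sigma(t)\sigma(s),
\end{equation}
where $\xi$ is a centred Gaussian process and $r$ is the response function of
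$\sigma$ itself. This self-consistent description is known as \emph{dynamical
mean-field theory}. Sompolinsky and Zippelius \cite{SZ} introduced it as the
mean-field theory of the Edwards--Anderson model with soft spins. For Ising spins
see \cite{Som,EO,Sz}.

We prove that \eqref{eq:dmft} is exact in the limit $d\to\infty$. Let $\mu$ be the
law of its solution on $[0,T]$, and let $P_A$ be the law, averaged over $J$, of the
spins and clocks in a finite set $A\subset\Z^d$. For Gaussian or $\pm1$ couplings,
Theorem~\ref{thm:EA} states that the relative entropy and the total variation
distance satisfy
\begin{equation}\label{eq:main}
\cH\big(P_A\,|\,\mu^{\otimes A}\big)\le \frac{C|A|}d,\qquad
\big\|P_A-\mu^{\otimes A}\big\|\le\frac{C|A|^2}d,
\end{equation}
and that the order $1/d$ is attained in both bounds. The geometry of the lattice
plays no role. On any finite set $V$, Theorems~\ref{thm:limit} and
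\ref{thm:entropy} give the same bounds for a site-dependent version of
\eqref{eq:dmft}, with $1/d$ replaced by
\begin{equation}\label{eq:eps}
\eps=\max_{i,j}v_{ij}+\max_i\sum_j\Big(\E\big[J_{ij}^2\wedge J_{ij}^4\big]
+\big|\E\big[J_{ij}^3\one_{\{|J_{ij}|\le1\}}\big]\big|\Big)\le3 .
\end{equation}
This quantity tends to zero if the rows of $J$ satisfy Lindeberg's condition
uniformly. The results therefore cover all regular graphs of large degree, Kac spin
glasses, diluted models of large mean degree, and the Sherrington--Kirkpatrick (SK)
model. The constants grow at most like the exponential of a power of $T$, so the
convergence in \eqref{eq:main} persists up to times that are a small power of
$\log d$. We do not treat longer times or zero temperature.

Rigorous work on \eqref{eq:dmft} has centred on the complete graph. The Langevin
dynamics of the SK model was analysed by Ben Arous and Guionnet \cite{BG,Gui}. See
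\cite{DLZ,DG} for universality, and \cite{AH} for rates of convergence when the
couplings are asymmetric. For Ising spins, Grunwald \cite{Gr} obtained large
deviation results, and Dandi, Gamarnik, Pernice and Zdeborov\'a \cite{DGPZ} treated
sequential updates in large blocks; see also \cite{DGPZ2}. Szamel \cite{Sz} notes
that the cavity derivation of \eqref{eq:dmft} has not been proved for Glauber
dynamics even in the SK model. For sparse variance profiles, Hachem \cite{Ha}
analysed finitely many steps of approximate message passing, on the event that $J$
has bounded operator norm. No such bound holds for \eqref{eq:EA}, where the norm is
$\sqrt{2d}$ for $\pm1$ couplings and infinite for Gaussian ones. In fixed
dimension, Ben Arous and Sortais \cite{BS} proved large deviation principles for the
Langevin dynamics of the Edwards--Anderson model. Its equilibrium behaviour in high
dimension is studied in \cite{St1,St2}, and the Kac limit of the free energy in
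\cite{FT}. We know of no earlier derivation of \eqref{eq:dmft} from the
nearest-neighbour model.

The argument is divided as follows. In Section~\ref{sec:MF} we solve the mean-field
equations by iteration. In Section~\ref{sec:limit} we detach one spin at a time,
replacing its couplings continuously by their mean-field counterparts. This is a
dynamical form of Talagrand's cavity interpolation \cite[Chapter 1]{Tal}, combined
with approximate integration by parts as in \cite{CH}. For local mean-field models
without disorder, a comparison with a process in which only the tagged spins follow
the limiting dynamics was used by Bovier, Ioffe and M\"uller \cite[Section 4]{BIM}.
Here the error made in detaching a spin is expressed through martingales and through
averages over its neighbours at earlier times. A supremum over all partly detached
systems then satisfies a closed Gronwall inequality, which is why no condition on
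the temperature, the volume or the cycles of the graph appears.
Section~\ref{sec:chaos} contains the entropy bound and a quenched statement.
Section~\ref{sec:EA} treats $\Z^d$ and proves the matching lower bounds.

\section{Local mean-field equations}\label{sec:MF}

Until Section~\ref{sec:EA} the set $V$ is finite. The letter $K$ stands for a
constant of the form $C(1+T)^q$, where $C$ depends only on $\beta,b$ and $q$ is
absolute. The letter $L$ stands for a constant of the form $e^K$. Both may change
from line to line. We write $\|P-Q\|=\sup_{|F|\le1}|P(F)-Q(F)|$.

\subsection{Histories and likelihoods}
For use in Theorem~\ref{thm:quenched} we allow one restart of the dynamics. Let
$\Theta$ be $\{0\}$ or $\{0,T/2\}$. At the times in $\Theta$ the spin $i$ is set to
values drawn in advance from a law $\nu_i$ on $\{\pm1\}^\Theta$, independently for
different $i$.

The \emph{history} of site $i$ is $\omega_i=(\pi_i,\eta_i)$. Here
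$\pi_i\subset(0,T)\setminus\Theta$ is the set of its rings, $n_i=|\pi_i|$, and
$\eta_i(t)$ is the value received at time $t\in\Theta\cup\pi_i$. We take paths to be
left-continuous, so $\sigma_i(t)$ is the last value received strictly before $t$.
We call $\gamma_i=(\pi_i,\eta_i|_\Theta)$ the \emph{input} of $i$, and
$\eta_i|_{\pi_i}$ its \emph{outcomes}. By Mecke's formula, a Poisson clock satisfies,
for $f\ge0$ and fixed $k$,
\begin{equation}\label{eq:mecke}
\E\Big[(1+n_i)^k\sum_{t\in\pi_i}f(t)\Big]\le K\int_0^Tf(t)\dd t .
\end{equation}

All processes in this paper use the update rule $p$, with fields of the form
\begin{equation}\label{eq:fields}
h_i(t)=\sum_jx_{ij}\sigma_j(t)+\xi_i(t)+\int_0^tR_i(t,s)\sigma_i(s)\dd s,
\qquad t\in\pi_i .
\end{equation}
The matrix $x$ is symmetric with zero diagonal, and the kernels $R_i$ are bounded.
Given the inputs, the vectors $(\xi_i(t))_{t\in\pi_i}$ are independent, centred and
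Gaussian, with covariances $C_i(t,s)$. Given the inputs, $x$ and $\xi$, the fields
are functions of the outcomes, and the outcomes have probability
\[
\Lambda=\prod_{i}\prod_{t\in\pi_i}p(\eta_i(t),h_i(t)).
\]

An \emph{observable} is a function $F(\omega,h)$ of the histories and of the
variables $h_i(t)$, $t\in\pi_i$. For fixed $\omega$ we require it to be smooth and
bounded in $h$, with bounded derivatives. Let $\|F\|_k$ be the supremum, over the
outcomes and over $h$, of the absolute values of $F$ and its partial derivatives of
order at most $k$. This is a function of the inputs. We say that $F$ is
\emph{determined by time $\tau$} if it involves only rings, spin values and fields
at times $t\le\tau$. Introduce the commuting operators
\[
D_{it}F=\frac1\Lambda\frac{\partial(\Lambda F)}{\partial h_i(t)}
=\frac{\partial F}{\partial h_i(t)}+a_i(t)F,\qquad
a_i(t)=\beta\big(\eta_i(t)-\tanh(\beta h_i(t)+b)\big),
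\]
and put $a_i(t,s)=D_{it}D_{is}1$. This equals $a_i(t)a_i(s)$ if $s\ne t$, and
$\partial_h^2p/p$ if $s=t$. These functions are bounded, as are their derivatives of
each order. Since $\sum_\eta p(\eta,h)=1$,
\begin{equation}\label{eq:score}
\sum_{\eta_i(t)=\pm1}p(\eta_i(t),h_i(t))\,a_i(t)
=\sum_{\eta_i(t)=\pm1}p(\eta_i(t),h_i(t))\,a_i(t,t)=0 .
\end{equation}
Finally, set
\begin{align*}
\cL_{ij}&=\sum_{t\in\pi_i}\sigma_j(t)D_{it}+\sum_{s\in\pi_j}\sigma_i(s)D_{js},\\
\cB_i(C,R)&=\frac12\sum_{t,t'\in\pi_i}C(t,t')D_{it}D_{it'}
+\sum_{t\in\pi_i}\Big(\int_0^tR(t,s)\sigma_i(s)\dd s\Big)D_{it}.
\end{align*}

\begin{lemma}\label{lem:der}
Fix the inputs and $x$. For every observable $F$ we have
$\partial_{x_{ij}}^k\E F=\E\cL_{ij}^kF$. If $(C_i,R_i)$ is an affine function of
$\theta\in[0,1]$ with slope $(\dot C,\dot R)$, then
$\partial_\theta\E F=\E\cB_i(\dot C,\dot R)F$ on $(0,1)$.
\end{lemma}

\begin{proof}
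The expectation $\E F$ is a finite sum, over the outcomes, of Gaussian integrals of
$\Lambda F$. For fixed outcomes, the fields \eqref{eq:fields} are affine in $x_{ij}$
and in $R_i$. This gives the first formula and the term with $\dot R$. For the term
with $\dot C$, write $\xi_i=\sqrt\theta\,\xi'+\sqrt{1-\theta}\,\xi''$, where
$\xi',\xi''$ are independent with the covariances at $\theta=1$ and $\theta=0$, and
use Gaussian integration by parts.
\end{proof}

\subsection{The self-consistent system}
Take $x=0$ in \eqref{eq:fields}, so that the sites evolve independently. The
correlation $c_i$ and the response $r_i$ of site $i$ are defined by
\begin{equation}\label{eq:cr}
c_i(t,s)=\E\,\sigma_i(t)\sigma_i(s),\qquad
\int_0^tr_i(t,s)f(s)\dd s=\E\Big[\sigma_i(t)\sum_{s\in\pi_i,\,s<t}f(s)a_i(s)\Big]
\end{equation}
for bounded measurable $f$. The last expression is the derivative of
$\E\sigma_i(t)$ at $\lambda=0$ when $\lambda f$ is added to the field. By Mecke's
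formula we may take for $r_i(t,s)$ the mean of $\sigma_i(t)a_i(s)$ with a ring added
at $s$. Thus $r_i$ is measurable and $|r_i|\le2\beta$.

\begin{definition}
The kernels $(C_i,R_i)_{i\in V}$ solve the \emph{local mean-field equations} if
\begin{equation}\label{eq:LMF}
C_i=\sum_jv_{ij}c_j,\qquad R_i=\sum_jv_{ij}r_j,\qquad i\in V .
\end{equation}
The pair $(\omega_i,h_i)$ is then called the \emph{effective process} of site $i$.
The law of $\omega_i$ is denoted by $\mu_i$, and $\mu_A=\bigotimes_{i\in A}\mu_i$.
\end{definition}

We identify response kernels that agree, for each $t$, at almost every $s$.

\begin{theorem}\label{thm:MF}
For any laws $\nu_i$ and any nonnegative matrix $v$ with row sums at most one, the
equations \eqref{eq:LMF} have exactly one solution.
\end{theorem}

The case of a single site with $v=1$ gives a precise meaning to \eqref{eq:dmft} and
defines $\mu$. By uniqueness, $\mu_i=\mu$ for all $i$ whenever the $\nu_i$ coincide
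and all row sums equal one. Also, the restriction of a solution to a shorter time
interval is the solution on that interval.

\subsection{The map $\Gamma$}
Consider families $\mathbf k=(c_i,r_i)_{i\in V}$ of measurable kernels, where $c_i$
is positive semidefinite, $c_i(t,t)=1$ and $|r_i|\le2\beta$. Given $\mathbf k$, define
$(C_i,R_i)$ by \eqref{eq:LMF}, and let $\Gamma\mathbf k$ be the family of
correlations and responses \eqref{eq:cr} of the resulting process. Put
\[
\rho_\tau(\mathbf k,\mathbf k')=\max_i\sup_{t,t'\le\tau}
\Big(|c_i-c_i'|(t,t')+\int_0^t|r_i-r_i'|(t,s)\dd s\Big).
\]
The metric $\rho_T$ is complete: a sequence with summable increments converges to
its pointwise upper limit.

\begin{proof}[Proof of Theorem~\ref{thm:MF}]
Let $F$ be one of the observables in \eqref{eq:cr}, with time arguments at most
$\tau$ and $|f|\le1$. Then $\|F\|_2\le K(1+n_i)$, and rings after $\tau$ may be
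deleted. Interpolate linearly between $\mathbf k$ and $\mathbf k'$. By
Lemma~\ref{lem:der}, the mean of $F$ changes by at most
$K\E\big[(1+n_i)^2\sum_{t\in\pi_i,\,t\le\tau}\rho_t(\mathbf k,\mathbf k')\big]$.
Using \eqref{eq:mecke} and taking the supremum over $F$, we get
\[
\rho_\tau(\Gamma\mathbf k,\Gamma\mathbf k')\le K\int_0^\tau\rho_t(\mathbf k,\mathbf k')\dd t .
\]
Hence $\Gamma^n$ has Lipschitz constant at most $(KT)^n/n!$, and $\Gamma$ has a
unique fixed point.
\end{proof}

\section{Mean-field limit}\label{sec:limit}

From now on $c_i$ and $r_i$ refer to the solution of \eqref{eq:LMF}. We connect
\eqref{eq:model} to the effective processes through a family of intermediate
dynamics. For a symmetric matrix $u$ with entries in $[0,1]$, take in
\eqref{eq:fields}
\begin{equation}\label{eq:interp}
x_{ij}=\sqrt{u_{ij}}\,J_{ij},\qquad C_i=\sum_j(1-u_{ij})v_{ij}c_j,\qquad
R_i=\sum_j(1-u_{ij})v_{ij}r_j ,
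\end{equation}
with $J$ independent of the inputs and of $\xi$. The choice $u\equiv1$ gives
\eqref{eq:model}. If $u_{ij}=0$ for all $j$, then site $i$ follows its effective
process and is independent of the other sites.

We will also condition on some of the inputs. A \emph{system} consists of a matrix
$u$, a set $S\subset V$ of \emph{pinned} sites, and prescribed inputs $\gamma_j$ for
$j\in S$. The other inputs keep their original laws. If pinned sites ring together,
they are updated independently. The \emph{size} of the system is
\[
m=\sum_{j\in S}(1+n_j).
\]
Conditioning on the input of a site $i\notin S$ gives another system, whose size
$m'$ satisfies
\begin{equation}\label{eq:size}
1+m'\le(1+m)(2+n_i).
\end{equation}
Expectations $\E$ always include the average over $J$. Given a system and a site
$i$, let $\E^\theta$ refer to the system in which $u_{ij}=u_{ji}$ is multiplied by
$\theta$ for every $j$. To pass from $\E=\E^1$ to $\E^0$ is to \emph{detach} $i$.

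\begin{definition}
Let $\chi_j=\chi_j(\omega_j,h_j)$ be an observable of site $j$ with
$\|\chi_j\|_6\le(1+n_j)^2$.
\begin{itemize}
\item[(i)] It is \emph{$\tau$-centred} if it is determined by time $\tau$ and has
mean zero under the effective process of $j$.
\item[(ii)] It is an \emph{innovation} if $\chi_j=\sum_{s\in\pi_j}y_j(s)$, where
$y_j(s)$ is determined by time $s$ and
$\sum_{\eta_j(s)=\pm1}p(\eta_j(s),h_j(s))\,y_j(s)=0$.
\end{itemize}
An \emph{average} is a sum $X=\sum_{j\notin S}w_j\chi_j$ with deterministic weights
$0\le w_j\le\eps$, $\sum_jw_j\le1$, in which either all $\chi_j$ are $\tau$-centred
or all are innovations. We call $X$ a $\tau$-centred average or an innovation
average accordingly.
\end{definition}

The first proposition expresses the effect of detaching a site through averages. We
write $h_S$ for the fields of the pinned sites, and
$[\varphi]=(\E\|\varphi\|_4^2)^{1/2}$. This number does not depend on $u$.

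\begin{proposition}\label{prop:cavity}
Take a system with $i\in S$. Let $\varphi=\varphi(\omega,h_S)$ be an observable, let
$Y$ be an average or the constant $1$, and suppose that both are determined by time
$\tau$. Then
\begin{equation}\label{eq:cavity}
\Big|\E[\varphi Y]-\E^0[\varphi Y]
-\int_0^1\sum_\alpha\E^\theta[X_\alpha\varphi_\alpha Y]\dd\theta\Big|
\le Km^4\eps\,[\varphi],
\end{equation}
where the sum has at most $K(1+n_i)^2$ terms, and:
\begin{itemize}
\item[(a)] $X_\alpha$ is an innovation average, or a $t_\alpha$-centred average with
$t_\alpha\in\pi_i\cap(0,\tau]$;
\item[(b)] $\varphi_\alpha$ is obtained from $\varphi$ by applying at most two of the
operators $D_{it}$ and multiplying by a function of $\omega_i$ bounded by $K$. In
particular, $\|\varphi_\alpha\|_k\le K\|\varphi\|_{k+2}$ for $k\le4$.
\end{itemize}
\end{proposition}

The second proposition says that averages are small in every system.

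\begin{proposition}\label{prop:averages}
In a system of size $m$, every average $X$ satisfies
\begin{align}
\E X^2&\le L(1+m)^4\eps,\label{eq:L2}\\
|\E X|&\le L(1+m)^6\eps.\label{eq:bias}
\end{align}
\end{proposition}

We record two consequences, which use only \eqref{eq:cavity}, \eqref{eq:L2} and the
Cauchy--Schwarz inequality. Let $\varphi=\varphi(\omega,h_S)$. If the site $i$ to be
detached is pinned, then
\begin{equation}\label{eq:det1}
|\E\varphi-\E^0\varphi|\le Lm^4\sqrt\eps\,[\varphi].
\end{equation}
If $i$ is any site, $\|\varphi\|_4\le1$, and $Y$ is an average without a term at $i$,
then
\begin{equation}\label{eq:det2}
|\E[\varphi Y]-\E^0[\varphi Y]|\le L(1+m)^6\eps .
\end{equation}
To obtain \eqref{eq:det2} for $i\notin S$, first condition on $\gamma_i$ and then use
\eqref{eq:size}.

These estimates give the mean-field limit. Let $P_A$ be the law of
$\omega_A=(\omega_i)_{i\in A}$ under \eqref{eq:model}, averaged over $J$.

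\begin{theorem}\label{thm:limit}
For every $A\subset V$,
\[
\|P_A-\mu_A\|\le L\,|A|^2\eps .
\]
\end{theorem}

\begin{proof}
Let $F=F(\omega_A)$ with $|F|\le1$. Starting from $u\equiv1$, detach the sites of $A$
one after another. At the end, the mean of $F$ is $\mu_A(F)$. It suffices to show
that each step changes the mean by at most $L|A|\eps$.

To detach $i$, condition on $\gamma_i$ and apply Proposition~\ref{prop:cavity} with
$S=\{i\}$, $\varphi=F$, $Y=1$ and $\tau=T$. Each $\varphi_\alpha$ is a function of
$(\omega_A,h_i)$ with $\|\varphi_\alpha\|_4\le K$. Let $Y_\alpha$ be $X_\alpha$ without
its terms in $A$, so that $\E^\theta|X_\alpha-Y_\alpha|\le K|A|\eps$. By
\eqref{eq:det2}, detaching all sites of $A$ changes
$\E^\theta[\varphi_\alpha Y_\alpha]$ by at most $L|A|(2+n_i)^6\eps$. Afterwards
$\varphi_\alpha$ and $Y_\alpha$ are independent, and \eqref{eq:bias} bounds the mean
of $Y_\alpha$. Therefore
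\[
|\E^\theta[X_\alpha\varphi_\alpha]|\le L|A|(2+n_i)^6\eps .
\]
Sum over $\alpha$ and average over $\gamma_i$.
\end{proof}

The two propositions are proved in the next two subsections.

\subsection{Proof of Proposition~\ref{prop:cavity}}
We first differentiate with respect to a single entry of $u$. Put
\[
\eps_{ij}=v_{ij}^2+\E\big[J_{ij}^2\wedge J_{ij}^4\big]
+\big|\E\big[J_{ij}^3\one_{\{|J_{ij}|\le1\}}\big]\big|,\qquad
\cA_{ij}=\tfrac12\cL_{ij}^2-\cB_i(c_j,r_j)-\cB_j(c_i,r_i).
\]
Note that $\sum_j\eps_{ij}\le\eps$.

\begin{lemma}\label{lem:edge}
Fix all inputs. For every observable $F$ and $0<u_{ij}<1$,
\[
\big|\partial_{u_{ij}}\E F-v_{ij}\E\cA_{ij}F\big|\le K\eps_{ij}(1+n_i+n_j)^4\|F\|_4 .
\]
\end{lemma}

\begin{proof}
Drop the indices on $u_{ij},v_{ij},J_{ij}$. By Lemma~\ref{lem:der}, the dependence of
$C_i,R_i,C_j,R_j$ on $u$ contributes exactly
$-v\,\E[\cB_i(c_j,r_j)F+\cB_j(c_i,r_i)F]$. Now hold these kernels fixed, and let
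$f(x)$ be the mean of $F$ when $\sqrt uJ$ is replaced by the number $x$. By
Lemma~\ref{lem:der}, the first four derivatives of $f$ are bounded by
$M=K(1+n_i+n_j)^4\|F\|_4$, and $\E f''(\sqrt uJ)=\E\cL_{ij}^2F$. Taylor's formula,
used separately for $|J|\le1$ and $|J|>1$, gives
\[
f'(\sqrt uJ)=f'(0)+\sqrt uJf''(0)+\tfrac u2J^2\one_{\{|J|\le1\}}f'''(0)
+O\big(M\sqrt u\,(|J|\wedge|J|^3)\big).
\]
Since $\E J=0$, it follows that
\[
\partial_u\E f(\sqrt uJ)=\frac{\E[Jf'(\sqrt uJ)]}{2\sqrt u}
=\frac v2f''(0)+O(M\eps_{ij}).
\]
Finally, $\E f''(\sqrt uJ)=f''(0)+O(Mv)$, again because $\E J=0$.
\end{proof}

Take $F=\varphi Y$. Rings after $\tau$ do not affect $F$, so we delete them. All sums
over rings in this subsection are thus restricted to $(0,\tau]$. By
Lemma~\ref{lem:edge},
\begin{equation}\label{eq:dtheta}
\partial_\theta\E^\theta F=\sum_jw_j\,\E^\theta\cA_{ij}F+O(Km^4\eps[\varphi]),
\qquad w_j=u_{ij}v_{ij}.
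\end{equation}
For the error we used $1+n_i+n_j\le m$ if $j\in S\setminus\{i\}$, and
$1+n_i+n_j\le m(1+n_j)$ if $j\notin S$. We also used
$\|F\|_4\le K\|\varphi\|_4\|Y\|_4$ and $\E\|Y\|_4^4\le K$, which holds because $Y$
involves only unpinned sites.

Two parts of the sum in \eqref{eq:dtheta} can be moved into the error. First, there
are at most $m$ terms with $j\in S$, and each is bounded by $Km^2\eps[\varphi]$.
Second, for $j\notin S$, a derivative of $F$ in the fields $h_j$ falls on the $j$-th
term of $Y$, whose weight is at most $\eps$. We may therefore replace $D_{js}$ and
$D_{js}D_{js'}$ by multiplication by $a_j(s)$ and $a_j(s,s')$. Since
$\sum_jw_j\le1$, the total cost of this is at most $Km^2\eps[\varphi]$.

The points of $\Theta\cup\pi_i$ cut $(0,\tau]$ into at most $n_i+2$ intervals $I$,
open on the left and closed on the right. They are deterministic because $i$ is
pinned, and on each of them $\sigma_i$ has a constant value $\sigma_i(I)$. After the
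above replacement, $\cA_{ij}$ becomes
\begin{equation}\label{eq:expansion}
\begin{split}
\frac12\sum_{t,t'\in\pi_i}\chi_j^{t,t'}D_{it}D_{it'}
&+\sum_{t\in\pi_i}\sum_I\sigma_i(I)\big(\chi_j^{t,I}+\tilde\chi_j^{t,I}\big)D_{it}\\
&+\frac12\sum_{I,I'}\sigma_i(I)\sigma_i(I')\tilde\chi_j^{I,I'}-\tilde\chi_j ,
\end{split}
\end{equation}
where, with $s,s'$ running over $\pi_j$ in all sums,
\begin{align*}
\chi_j^{t,t'}&=\sigma_j(t)\sigma_j(t')-c_j(t,t'),\\
\chi_j^{t,I}&=\sigma_j(t)\sum_{s\in I,\,s<t}a_j(s)-\int_{I\cap(0,t)}r_j(t,s)\dd s,\\
\tilde\chi_j^{t,I}&=\sigma_j(t)\sum_{s\in I,\,s\ge t}a_j(s),\qquad\qquad
\tilde\chi_j^{I,I'}=\sum_{s\in I,\,s'\in I'}a_j(s,s'),\\
\tilde\chi_j&=\frac12\sum_{s,s'}c_i(s,s')a_j(s,s')
+\sum_sa_j(s)\int_0^sr_i(s,t)\sigma_j(t)\dd t .
\end{align*}
Each of these is an observable of site $j$ with $\|\cdot\|_6\le K(1+n_j)^2$. Divide
them by $K$. By \eqref{eq:cr}, the first is then $(t\vee t')$-centred and the second
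is $t$-centred. The other three are innovations by \eqref{eq:score}, as one sees by
grouping the double sums according to the later of $s$ and $s'$.

Multiplying by $w_j$ and summing over $j\notin S$ turns these observables into
averages $X_\alpha$ as in (a). Since $Y$ does not depend on $h_i$, the operators
$D_{it}$ commute with multiplication by $Y$, and they produce the observables
$\varphi_\alpha$ of (b). Integration over $\theta$ gives \eqref{eq:cavity}. \qed

\subsection{Proof of Proposition~\ref{prop:averages}}
Suppose first that $X$ is an innovation average. Given the inputs, $J$, $\xi$ and
all outcomes before time $s$, the variable $y_j(s)$ has mean zero. Unpinned sites
almost surely have distinct ring times. Hence the $\chi_j$ are centred and
orthogonal, and
\begin{equation}\label{eq:innov}
\E X=0,\qquad \E X^2=\sum_jw_j^2\,\E\chi_j^2\le K\eps .
\end{equation}

\emph{Proof of \eqref{eq:L2}.} Let $G(\tau)$ be the supremum of
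$(\E X^2)^{1/2}/(1+m)^2$ over all systems and all $\tau$-centred averages. The
function $G$ is nondecreasing. It is bounded, because
$|X|\le\sum_{j\notin S}w_j(1+n_j)^2$. For a $\tau$-centred average $X$, put
$Y_i=X-w_i\chi_i$. Then
\begin{equation}\label{eq:square}
\E X^2\le K\eps+\sum_{i\notin S}w_i\,\E[\chi_iY_i].
\end{equation}
Fix $i\notin S$. Once $i$ is detached, $\chi_i$ has mean zero and is independent of
$Y_i$, so $\E^0[\chi_iY_i]=0$. Condition on $\gamma_i$, and apply
Proposition~\ref{prop:cavity} with $\varphi=\chi_i$ and $Y=Y_i$. In
\eqref{eq:cavity} we bound $|\varphi_\alpha|$ by $K(1+n_i)^2$. We bound the $L^2$
norms of $X_\alpha$ and $Y_i$ by \eqref{eq:innov} and the definition of $G$, which
applies to each of the systems $\E^\theta[\,\cdot\,|\gamma_i]$. This yields
\begin{multline*}
\big|\E[\chi_iY_i\,|\,\gamma_i]-\E^0[\chi_iY_i\,|\,\gamma_i]\big|\\
\le K(1+n_i)^4(1+m')^4\Big(\eps+G(\tau)\sqrt\eps
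+G(\tau)\sum_{t\in\pi_i,\,t\le\tau}G(t)\Big).
\end{multline*}
Average over $\gamma_i$ with the help of \eqref{eq:size} and \eqref{eq:mecke}, and
insert the result into \eqref{eq:square}. After dividing by $(1+m)^4$ and taking the
supremum, we obtain
\[
G(\tau)^2\le K\eps+KG(\tau)\Big(\sqrt\eps+\int_0^\tau G(t)\dd t\Big).
\]
Thus $G(\tau)\le K\sqrt\eps+K\int_0^\tau G(t)\dd t$, and Gronwall's lemma gives
$G(T)\le L\sqrt\eps$. This proves \eqref{eq:L2}, and with it \eqref{eq:det1} and
\eqref{eq:det2}.

\emph{Proof of \eqref{eq:bias}.} Let $B(\tau)$ be the supremum of
$|\E\chi_i|/(1+m)^6$ over all systems, all $i\notin S$ and all $\tau$-centred
$\chi_i$. This function is bounded and nondecreasing, and every $\tau$-centred
average satisfies $|\E X|\le(1+m)^6B(\tau)$.

Given such a $\chi_i$, condition on $\gamma_i$ and apply
Proposition~\ref{prop:cavity} with $\varphi=\chi_i$ and $Y=1$. Each $\varphi_\alpha$
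is a function of $(\omega_i,h_i)$ with $\|\varphi_\alpha\|_4\le K(1+n_i)^2$. It
becomes independent of $X_\alpha$ when $i$ is detached. So \eqref{eq:det2} gives, in
the conditioned system,
\[
\big|\E^\theta[X_\alpha\varphi_\alpha]-\E^0X_\alpha\,\E^0\varphi_\alpha\big|
\le L(1+n_i)^2(1+m')^6\eps .
\]
Moreover, $\E^0X_\alpha$ either vanishes or is bounded in absolute value by
$(1+m')^6B(t_\alpha)$. Consequently
\[
\big|\E[\chi_i\,|\,\gamma_i]-\E^0[\chi_i\,|\,\gamma_i]\big|
\le(1+n_i)^4(1+m')^6\Big(L\eps+K\sum_{t\in\pi_i,\,t\le\tau}B(t)\Big).
\]
Average over $\gamma_i$ and recall that $\E^0\chi_i=0$. We find
$B(\tau)\le L\eps+K\int_0^\tau B(t)\dd t$, and hence $B(T)\le L\eps$. \qed

\section{Propagation of chaos}\label{sec:chaos}

Theorem~\ref{thm:limit} is informative when $|A|\ll\eps^{-1/2}$. The next bound is
linear in $|A|$. It controls the entropy per site of the whole system, and by
Pinsker's inequality it gives asymptotic independence of any $o(1/\eps)$ spins.

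\begin{theorem}\label{thm:entropy}
For every $A\subset V$,
\[
\cH(P_A\,|\,\mu_A)\le L\,|A|\,\eps .
\]
\end{theorem}

\begin{proof}
The inputs have the same law under $P_A$ and $\mu_A$. Condition on them and apply the
chain rule to the outcomes, site by site. By convexity of the relative entropy,
each term can only grow if we condition on all other histories. Therefore
\begin{equation}\label{eq:chain}
\cH(P_A\,|\,\mu_A)\le\sum_{i\in A}\E\,\cH\Big(
P_V\big(\eta_i\in\cdot\,|\,\gamma_i,\omega_{V\setminus i}\big)\,\Big|\,
\mu_i\big(\eta_i\in\cdot\,|\,\gamma_i\big)\Big).
\end{equation}
Fix $i$ and $\gamma_i$, and consider the system with $u\equiv1$ and $S=\{i\}$. Let
$P^\theta$ be the law of $\omega$ under $\E^\theta$, and put
$Q=P^1_{V\setminus i}\otimes\mu_i(\cdot\,|\,\gamma_i)$. The $i$-th term of
\eqref{eq:chain} is the mean over $\gamma_i$ of $\cH(P^1|Q)$.

We first compare $P^1$ with $P^0$. For $F=F(\omega)$ with $|F|\le1$, the observables
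of Proposition~\ref{prop:cavity}(b) satisfy $|F_\alpha|\le K|F|$. So
\eqref{eq:cavity} and \eqref{eq:L2} give, with $\kappa=L(1+n_i)^4\sqrt\eps$,
\begin{equation}\label{eq:hell}
\sup_\theta|\E^\theta F-\E^0F|\le\kappa\sup_\theta(\E^\theta F^2)^{1/2}+\kappa^2 .
\end{equation}
Let $f_0,f_1$ be the densities of $P^0,P^1$ with respect to a dominating measure, and
choose $F=(f_1-f_0)/(f_1+f_0)$, with $0/0=0$. Then
\[
\Delta:=\int\frac{(f_1-f_0)^2}{f_1+f_0}=\E^1F-\E^0F=\E^1F^2+\E^0F^2 .
\]
Put $M=\sup_\theta(\E^\theta F^2)^{1/2}$. Applied to $F$, the bound \eqref{eq:hell}
gives $\Delta\le\kappa M+\kappa^2$. Applied to $F^2$, it gives
$M^2\le\Delta+\kappa M+\kappa^2$. Hence $M\le3\kappa$ and $\Delta\le4\kappa^2$. The
Hellinger distance $\mathsf d(P^1,P^0)=\|\sqrt{f_1}-\sqrt{f_0}\|_{L^2}$ is at most
$\sqrt\Delta\le2\kappa$.

Since $P^0=P^0_{V\setminus i}\otimes\mu_i(\cdot\,|\,\gamma_i)$, we have
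\[
\mathsf d(P^0,Q)=\mathsf d(P^0_{V\setminus i},P^1_{V\setminus i})\le2\kappa,
\qquad\text{and so}\qquad \mathsf d(P^1,Q)\le4\kappa .
\]
Next, $\log p(\eta,h)\ge-\log2-2|\beta h+b|$. Jensen's inequality for the integral
over $\xi_i$ shows that each sequence of outcomes has probability at least
$e^{-Kn_i}$ under $\mu_i(\cdot\,|\,\gamma_i)$. Thus
$\mathrm dP^1/\mathrm dQ\le e^{Kn_i}$. The elementary inequality
$x\log x-x+1\le C(1+\log_+x)(\sqrt x-1)^2$ now yields
\[
\cH(P^1|Q)\le K(1+n_i)\,\mathsf d(P^1,Q)^2\le L(1+n_i)^9\eps .
\]
Average over $\gamma_i$ and insert this into \eqref{eq:chain}.
\end{proof}

In the symmetric case the convergence also holds for typical couplings.

\begin{theorem}\label{thm:quenched}
Let $b=0$ and $\Theta=\{0\}$, and let the initial spins be uniform. For every
$A\subset V$ and every $F=F(\omega_A)$ with $|F|\le1$,
\[
\E\big(\E[F\,|\,J]-\mu_A(F)\big)^2\le L\,|A|^2\eps .
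\]
\end{theorem}

\begin{proof}
Run the dynamics on $[0,2T]$, with a restart at time $T$ from new independent uniform
spins. Given $J$, the two halves $\omega',\omega''$ are independent copies of the
original process. With $\bar F=F-\mu_A(F)$, the quantity to be bounded is
$\E[\bar F(\omega')\bar F(\omega'')]$.

To solve \eqref{eq:LMF} on $[0,2T]$, use the solution for $[0,T]$ in each half, and
let the kernels vanish when $s$ and $t$ lie in different halves. The two halves of
the resulting process are independent. Also $\E\sigma_i(t)=0$, by the symmetry
$(\eta_i,\xi_i)\mapsto(-\eta_i,-\xi_i)$. By \eqref{eq:cr}, the correlation and the
response between the halves vanish, so this is indeed the solution. Under it,
$\bar F(\omega')\bar F(\omega'')$ has mean zero. Apply Theorem~\ref{thm:limit}.
\end{proof}

\section{The Edwards--Anderson model}\label{sec:EA}

We return to \eqref{eq:EA}, with $\Theta=\{0\}$ and identically distributed initial
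spins. Write $z=2d$ and $i\sim j$ for neighbours. Let $A^\circ$ be the set of sites
of $A$ all of whose neighbours lie in $A$. The parameter \eqref{eq:eps} becomes
\[
\eps_d=\frac1z+\E\Big[g^2\wedge\frac{g^4}z\Big]
+\frac1{\sqrt z}\big|\E\big[g^3\one_{\{|g|\le\sqrt z\}}\big]\big| .
\]
It tends to zero by dominated convergence. If $\E g^3=0$ and $\E g^4<\infty$, then
$\eps_d\le(1+2\E g^4)/z$.

\begin{theorem}\label{thm:EA}
Let $\beta,T>0$ and $b\in\R$.
\begin{itemize}
\item[(i)] For every $d$ and every finite $A\subset\Z^d$,
\[
\cH(P_A\,|\,\mu^{\otimes A})\le L|A|\eps_d,\qquad
\|P_A-\mu^{\otimes A}\|\le L|A|^2\eps_d .
\]
Theorem~\ref{thm:quenched} also holds on $\Z^d$, with $\eps=\eps_d$.
\item[(ii)] Suppose that $\E g^3=0$ and $\E g^4<\infty$. There is $\delta>0$ such
that, for all large $d$, all finite $A\subset\Z^d$ and all $i\sim j$,
\[
\cH(P_A\,|\,\mu^{\otimes A})\ge\frac{\delta|A^\circ|}d,\qquad
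\|P_{\{i,j\}}-\mu^{\otimes2}\|\ge\frac\delta d .
\]
\end{itemize}
\end{theorem}

\subsection{Upper bounds}
Realise each update with an independent uniform variable. The histories in $A$ are
found by following chains of rings, at neighbouring sites and decreasing times, that
start in $A$. The mean number of chains with $k$ rings is at most $|A|(zT)^k/k!$.
This defines the dynamics on $\Z^d$ for every $J$. It also couples it to the dynamics
on a torus of side $\ell$, with the same couplings and initial spins near $A$, so
that the histories in $A$ agree with probability tending to one as $\ell\to\infty$.
On a torus with $\ell\ge3$ we have $\eps=\eps_d$ and $\mu_i=\mu$. Part (i) follows
from Theorems~\ref{thm:limit}, \ref{thm:entropy} and \ref{thm:quenched}, and from the
lower semicontinuity of the relative entropy.

\subsection{Lower bounds}
We show that a spin is more likely to keep its value when more of its neighbours
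have been updated, since these have then reacted to it. Both distances in (ii) are
nondecreasing in $T$, so we may assume that $T=2\tau\le1$ with $\tau$ small. The
constants in $O(\cdot)$ below depend on neither $\tau$ nor $d$ nor $\ell$. Fix $i$
and put
\[
e_j=\one_{\{\pi_j\cap(0,\tau)\ne\emptyset\}}-(1-e^{-\tau}),\qquad
Z=\frac1{\sqrt{z\tau}}\sum_{j\sim i}e_j .
\]
Then $\E Z=0$ and $\E Z^2\le1$. Let $f=\eta_i(0)\eta_i(t)$ if $\pi_i=\{t\}$ with
$t>\tau$, and let $f=0$ otherwise. We claim that, for a suitable $\tau$, there is
$\delta'>0$ such that
\begin{equation}\label{eq:lower}
\E[fZ]\ge\delta'z^{-1/2}\qquad\text{for all large }d .
\end{equation}
Since $fZ$ is bounded and local, it suffices to prove this on tori.

\smallskip\noindent\textsc{Step 1.}
Pin an input $\gamma_i$ with $\pi_i=\{t\}$, $t>\tau$. Apply
Proposition~\ref{prop:cavity} with $Y=1$ to $\varphi=fZ$, which is determined by time
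$t$. In \eqref{eq:expansion} there is a single interval $I=(0,t]$. Moreover,
$\chi_j^{t,t}=0$, and $\tilde\chi_j^{t,I}=0$ almost surely. Write
\[
\psi=\eta_i(t)a_i(t),\qquad\chi_j=\chi_j^{t,I},\qquad
\chi_j'=\tfrac12\tilde\chi_j^{I,I}-\tilde\chi_j .
\]
Since $\E^0[fZ]=0$, we obtain
\begin{equation}\label{eq:low1}
\E[fZ\,|\,\gamma_i]=\int_0^1\frac1z\sum_{j\sim i}
\E^\theta\big[(\chi_j\psi+\chi_j'f)Z\big]\dd\theta+O(1/z).
\end{equation}
We have $|1-c_i|\le4\tau$ and $|r_i|\le2\beta$, so $\chi_j'=O(\tau n_j^2)$. By the
orthogonality used in \eqref{eq:innov}, the terms with $\chi_j'$ contribute
$O(\tau z^{-1/2})$ in total.

\smallskip\noindent\textsc{Step 2.}
Split $Z=Z_j+e_j/\sqrt{z\tau}$. Condition on $\gamma_j$ and detach $j$. Since
$[\chi_j\psi Z_j]=O(\tau+n_j)$, the bound \eqref{eq:det1} shows that the mean of
$\chi_j\psi Z_j$ changes by $O\big((1+n_j)^4(\tau+n_j)z^{-1/2}\big)$. After averaging
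over $\gamma_j$, the mean in the detached system is zero, because $\chi_j$ is then
centred and independent of $\psi Z_j$. Hence
\begin{equation}\label{eq:low2}
\E^\theta[\chi_j\psi Z_j]=O(\tau z^{-1/2}).
\end{equation}
In the same way, detaching $j$ and then $i$ gives
\[
\E^\theta[\chi_j\psi e_j]=\hat\E[\chi_je_j]\;\hat\E[\psi\,|\,\gamma_i]+O(z^{-1/2}),
\]
where $\hat\E$ refers to the effective processes.

At the first ring $s$ of an effective process, the field is $\zeta+O(\tau)$, where
$\zeta$ is standard Gaussian given the input. Thus $\eta(s)a(s)$ has conditional mean
$\kappa_0+O(\tau)$, where
\[
\kappa_0=\beta\,\E\cosh^{-2}(\beta\zeta+b)>0 .
\]
In particular, $\hat\E[\psi\,|\,\gamma_i]=\kappa_0+O(\tau)$. Since $e_j$ is centred,
$\hat\E[\chi_je_j]=\hat\E\big[e_j\sigma_j(t)\sum_{s\in\pi_j,\,s<t}a_j(s)\big]$. Clocks
whose only ring lies in $(0,\tau)$ contribute $\kappa_0\tau+O(\tau^2)$ to this mean.
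All other clocks contribute $O(\tau^2)$. Therefore
\begin{equation}\label{eq:low3}
\E^\theta[\chi_j\psi e_j]=\kappa_0^2\tau+O(\tau^2)+O(z^{-1/2}).
\end{equation}
Together, \eqref{eq:low1}--\eqref{eq:low3} yield
\[
\E[fZ\,|\,\gamma_i]=z^{-1/2}\big(\kappa_0^2\sqrt\tau+O(\tau)\big)+O(\tau^{-1/2}z^{-1}).
\]
The inputs $\gamma_i$ under consideration have probability $\tau e^{-2\tau}$. We fix
$\tau$ small enough, and \eqref{eq:lower} follows.

\smallskip\noindent\textsc{Step 3.}
By the symmetry of the lattice,
$\E[fe_j]=\sqrt{\tau/z}\;\E[fZ]\ge\delta'\sqrt\tau/z$ for every $j\sim i$. Under
$\mu^{\otimes2}$ the variable $fe_j$ has mean zero, and $|fe_j|\le1$. This proves the
bound in total variation.

For the entropy, condition on the inputs $\gamma_A$. Superadditivity of the entropy
relative to a product measure gives
\[
\cH(P_A\,|\,\mu^{\otimes A})\ge\sum_{i\in A^\circ}
\E\,\cH\Big(P_A(\eta_i\in\cdot\,|\,\gamma_A)\,\Big|\,\mu(\eta_i\in\cdot\,|\,\gamma_i)\Big).
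\]
By Pinsker's inequality, the $i$-th term is at least $\frac12\E W^2$, where
$W=\E[f\,|\,\gamma_A]-\mu(f\,|\,\gamma_i)$. For $i\in A^\circ$, the variable $Z$ is a
centred function of $\gamma_A$ that is independent of $\gamma_i$. So
$\E[WZ]=\E[fZ]$, and \eqref{eq:lower} implies $\E W^2\ge\delta'^2/z$. This completes
the proof of Theorem~\ref{thm:EA}. \qed

\end{document}
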